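\documentclass[12pt]{amsart}
\usepackage{amssymb}

\title[Non--Hermitian random Toeplitz matrices]{Brown measure and eigenvalues of non--Hermitian random Toeplitz matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\E}{{\mathbb{E}}}
\newcommand{\Prob}{{\mathbb{P}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\Oo}{{\mathcal{O}}}
\newcommand{\Es}{{\mathcal{S}}}
\newcommand{\Ev}{{\mathcal{E}}}
\newcommand{\Ka}{{\mathcal{K}}}
\newcommand{\te}{{\mathbf{t}}}
\newcommand{\gwia}{^{\star}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\begin{abstract}
We prove that the eigenvalue distribution of a non--Hermitian Toeplitz matrix with independent identically distributed diagonals converges to the Brown measure of an explicit operator. We assume only that the entries are centered and have finite variance; random signs are allowed. The main step shows that a random Toeplitz matrix with any nonconstant distribution of entries is invertible with probability tending to one. It follows also that Toeplitz noise regularizes the Brown measure of deterministic Toeplitz matrices.
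\end{abstract}

\maketitle

\section{Introduction}

The problem of finding the eigenvalue distribution of a Toeplitz matrix $(\xi_{i-j})_{1\leq i,j\leq N}$ with independent random diagonals is easy to state, but such a matrix contains only $2N-1$ random variables and few of the usual methods apply to it. For symmetric matrices the question was raised by Bai \cite{Bai} and answered by Bryc, Dembo and Jiang \cite{BDJ} and by Hammond and Miller \cite{HM}, in both cases by computing moments.

If the matrix is not normal, moments only provide a candidate for the limit, namely the Brown measure of the limit in $\star$--moments. The candidate can be wrong, and the standard counterexample, the nilpotent shift, is itself a Toeplitz matrix. \'Sniady \cite{Sni} showed that it becomes right after a small correction with $N^2$ independent Gaussian entries is added. Much smaller corrections of this kind were studied later, in particular for Toeplitz matrices \cite{GWZ,BPZ,SjV}. To dispense with the correction one has to control the smallest singular values of the original matrix. This has been done for matrices with independent entries \cite{TV}, and recently for polynomials in such matrices \cite{Han,CKMYZ} and for regular digraphs \cite{HH}.

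For non--Hermitian random Toeplitz matrices (see \cite{Bose} for the background and \cite{Mec} for the circulant case) we are not aware of a proof of convergence for any distribution of the entries. For entries with atoms there is an even more basic obstacle: to our knowledge the analogue of the theorem of Koml\'os \cite{Kom}, that a random sign matrix is invertible with high probability, was not known. No row of a Toeplitz matrix can be resampled independently of the others, and resampling a corner entry gives only a constant probability of success. Over a field with $q$ elements a uniform Toeplitz or Hankel matrix is singular with probability $1/q$ in every size \cite{Day}.

In this article we solve both problems. We show that the singularity probability tends to zero for every nonconstant distribution of the entries. If the entries are centered and have finite variance, we show that the empirical distribution of eigenvalues converges in probability to a universal limit, which is the expected Brown measure.

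The same proof applies to the sum of a random Toeplitz matrix and a deterministic one with a square integrable symbol. The limit is then a classical convolution. In particular, for such deterministic matrices the Gaussian correction of \cite{Sni} can be replaced by a Toeplitz matrix built from $2N-1$ random signs.

Our method starts from the classical relation between Hankel matrices and Pad\'e approximation. The corank of a Hankel matrix is an invariant of a lattice over the field of Laurent series, and enlarging the matrix makes the lattice perform a random walk. Walks of this form were used in Diophantine approximation on fractals by Simmons and Weiss \cite{SW}. We show that lattices which lead to a singular matrix with positive probability are rigid, and then that rigidity is impossible in characteristic zero. The rigidity argument is an algebraic version of the shearing of Ratner \cite{Rat} and the exponential drift of Benoist and Quint \cite{BQ}, although we use no theorem from these papers. An estimate for rectangular Hankel matrices turns this exact statement into a bound on the smallest singular value. The description of the limit operator, and the idea of averaging over the eigenvalues of a circulant matrix, come from the work of Sen and Vir\'ag \cite{SV} on the symmetric case.

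\section{Preliminaries}

\subsection{Fuglede--Kadison determinant and Brown measure}
Let $\phi$ be a faithful normal tracial state on a von Neumann algebra. For $M\in L^2(\phi)$ and $\eta>0$ we put
$$L_\eta(M)=\tfrac12\,\phi\big[\ln(\eta^2+M\gwia M)\big],\qquad
S_\eta(M)=\phi\big[\eta^2(\eta^2+M\gwia M)^{-1}\big].$$
Then $\eta\,\partial_\eta L_\eta=S_\eta$, and the Fuglede--Kadison determinant is given by $\ln\Delta(M)=\lim_{\eta\to0}L_\eta(M)$. The Brown measure $\mu_M$ is the unique probability measure which integrates $\ln^+|\lambda|$ and satisfies
$$\ln\Delta(M-z)=\int\ln|\lambda-z|\,d\mu_M(\lambda)\qquad(z\in\C);$$
see \cite[Theorem 2.7]{HS}. For matrices with the normalized trace $\tr$ it is the empirical distribution of eigenvalues.

We use two standard consequences of the resolvent formula. The function $L_\eta$ is Lipschitz in the norm of $L^2(\phi)$, with constant $1/(2\eta)$. For $i\leq3$, the derivatives of order $i$ of $L_\eta$ and $S_\eta$ in a direction $E$ are bounded by $C\|E\|^i\eta^{-i}$.

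\subsection{Toeplitz and Hankel matrices}
Let $(\xi_i)_{i\in\Z}$ be independent copies of a complex random variable $\xi$. For a function $f\in L^2$ on the unit circle we write
$$X^{(N)}=N^{-1/2}(\xi_{i-j})_{1\leq i,j\leq N},\qquad
T^{(N)}(f)=\big(\hat f(i-j)\big)_{1\leq i,j\leq N}.$$
For a sequence $(h_l)_{l\geq1}$ we denote by $H_{n,n'}$ the Hankel matrix $(h_{i+j-1})$ with $n$ rows and $n'$ columns. Reversing the order of the columns turns a Toeplitz matrix into a Hankel matrix with the same singular values. We denote the smallest singular value by $s_{\min}$.

\subsection{The limit operator}
Let $D$ be the random diagonal operator on $\ell^2(\Z)$ whose entries are independent, centered, rotation invariant complex Gaussians with second absolute moment $2$. Let $P$ be the convolution operator whose Fourier multiplier is the indicator of the upper half of the circle. Stationary random operators on $\ell^2(\Z)$ form a von Neumann algebra with the trace $\E\langle\,\cdot\,e_0,e_0\rangle$, and $P$ is a projection of trace $1/2$. We consider the corner of this algebra given by $P$, with the normalized trace $\phi=2\E\langle\,\cdot\,e_0,e_0\rangle$, and define
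$$\te=PDP\in L^2(\phi).$$

\subsection{Lattices}
Let $\Bbbk\supseteq\C$ be an algebraically closed field, $K=\Bbbk((x))$ and $\Oo=\Bbbk[[x]]$. The valuation $\val$ of a series, or of a vector of series, is the lowest exponent which occurs in it. We put
$$\Lambda_0=\Bbbk[x^{-1}]^2,\qquad
a=\begin{pmatrix}x^{-1}&0\\0&x\end{pmatrix},\qquad
u(y)=\begin{pmatrix}1&y\\0&1\end{pmatrix},$$
so that $a^{-t}u(y)a^t=u(x^{2t}y)$. A \emph{lattice} is a module $M\Lambda_0$ with $M\in SL_2(K)$.

By the Birkhoff factorization every lattice can be written as $\Lambda=ka^{-r}\Lambda_0$ with $k\in SL_2(\Oo)$ and $r\geq0$. We call
$$r=r(\Lambda)=\dim(\Lambda\cap x\Oo^2)$$
the \emph{corank} of $\Lambda$. The following facts can be read off from the factorization.
\begin{itemize}
\item The corank is the largest valuation of a nonzero vector of $\Lambda$. It is invariant under $SL_2(\Oo)$, and $|r(a\Lambda)-r(\Lambda)|\leq1$.
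\item A primitive vector of $\Lambda$ has valuation either $r$ or at most $-r$.
\item If $r=0$, there is exactly one choice of $k$ with $k\equiv1\pmod x$.
\end{itemize}

Let $h=\sum_{l\geq1}h_lx^l$. The lattice $a^Nu(h)\Lambda_0$ consists of the vectors $(x^{-N}(R+hQ),x^NQ)$ with $R,Q\in\Bbbk[x^{-1}]$. Such a vector lies in $x\Oo^2$, for a suitable and unique $R$, exactly when $Q$ has degree less than $N$ and its coefficients form a null vector of $H_{N,N}$. Therefore
\begin{equation}\label{eq:hankel}
\dim\ker H_{N,N}=r\big(a^Nu(h)\Lambda_0\big).
\end{equation}
Adding $c$ to $h_{2N-j}$ multiplies this lattice by $u(cx^{-j})$.

Let $\mathcal P$ be the space of polynomials in $y_1,y_2,y_3$ which have degree at most $3$ and are affine in $y_1$. We write $\partial$ for the derivative in $y_1$.

\begin{lemma}\label{lem:tau}
For every lattice $\Lambda$, the set of $(y_1,y_2,y_3)\in\Bbbk^3$ such that
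$$r\big(u(y_1x^{-1}+y_2x^{-2}+y_3x^{-3})\Lambda\big)>0$$
is the zero set of an element of $\mathcal P$. If $r(a^{-1}\Lambda)=0$, this set does not contain the $y_1$--axis.
\end{lemma}
\begin{proof}
For large $s$ the space $\Lambda\cap x^{1-s}\Oo^2$ has dimension $2s$. The requirement that $v_2$ and $v_1+yv_2$ belong to $x\Oo$ amounts to $2s$ linear equations on this space. Only three of them involve $y$, they do so affinely, and only one involves $y_1$. Their determinant is the required polynomial.

Suppose that $r(a^{-1}\Lambda)=0$, and that a nonzero $v\in\Lambda$ satisfies these equations for $y=y_1x^{-1}$. Then $a^{-1}v\in x\Oo\times\Oo$. The vectors of $a^{-1}\Lambda$ with this property form a line, and for the nonzero ones the second coordinate is a unit. So $v$ is determined up to a scalar and $\val v_2=1$, which determines $y_1$.
\end{proof}

We denote by $\tau_\Lambda\in\mathcal P$ the reduced equation of the set in Lemma \ref{lem:tau}. It is defined up to a scalar; it is $0$ if the set is $\Bbbk^3$, and $1$ if the set is empty.

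\section{Coranks of random lattices}\label{sec:lattices}

In this section $0<\theta<1$ is fixed and $q=\max(\theta,1-\theta)$. The random variables $\zeta_1,\zeta_2,\dots$ are independent, and $\zeta_j$ takes two distinct complex values $\alpha_j,\beta_j$ with probabilities $\theta,1-\theta$. We call $\zeta_j$ the \emph{digit at depth $j$} and write
$$y_{i,j}=\sum_{i<l\leq j}\zeta_lx^{-l}.$$
We define
$$\varpi_j(R)=\sup\Big\{\Prob\big[r(u(y_{0,j})\Lambda)>0\big]:\ r(a^{-\lceil j/2\rceil}\Lambda)\leq R\Big\}.$$
The event in this formula is given by rank conditions on finitely many coefficients of the matrix $k$ in the Birkhoff factorization. By elimination of quantifiers, $\varpi_j(R)$ does not depend on $\Bbbk$ and is a Borel function of the numbers $\alpha_l,\beta_l$.

\begin{theorem}\label{theo:lattice}
For every $R$ we have $\lim_{j\to\infty}\varpi_j(R)=0$.
\end{theorem}

We need two lemmas. Let us call a lattice $\Lambda$ \emph{$j$--admissible} if $r(a^{-\lceil j/2\rceil}\Lambda)\leq j/10$. This property is not affected by multiplication by $u(y)$ with $\val y\geq-j$.

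\begin{lemma}\label{lem:return}
Let $\Lambda$ be $j$--admissible and let $\Lambda'=u(y_{0,j})\Lambda$. If $J,i\geq0$ and $J+i\leq j/4$, then
$$\Prob\big[r(a^{-t}\Lambda')>0\text{ for all }J\leq t\leq J+i\big]\leq Cq^i,$$
where $C$ depends only on $q$. Consequently $\Prob[r(a^{-J}\Lambda')>i]\leq Cq^i$, and for $3\leq i\leq j/4$ the lattice $u(y_{i,j})\Lambda$ is $i$--admissible with probability at least $1-Cq^{i/10}$.
\end{lemma}
\begin{proof}
Let $0\leq t\leq t_0=\lceil j/2\rceil$ and condition on the digits at depth greater than $2t$. Then $a^{-t}\Lambda'=u(w)\Gamma$, where $\Gamma$ is a fixed lattice and the coefficients of $w\in\Oo$ are the remaining digits.

Let $r=r(\Gamma)$, let $x^rv$ be a primitive vector of $\Gamma$ of valuation $r$, and let $\nu_t=\val(v_1+wv_2)$. If $v_2$ is not a unit then $\nu_t=0$. Otherwise the condition $\nu_t\geq l$ prescribes the first $l$ coefficients of $w$. In both cases $\Prob[\nu_t\geq l]\leq q^{l-1}$ for $l\leq2t$.

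The vector $a^su(w)x^rv$ is primitive in $a^{s-t}\Lambda'$. Its valuation is $r$ for $s=0$, changes by at most one at each step, and is at most $r+\nu_t-s$. Hence it vanishes for some $0\leq s\leq r+\nu_t$, and then $r(a^{s-t}\Lambda')=0$.

On the event in the statement there are two possibilities. If the corank is positive at all times from $J$ to $t_0$, then $\nu_{t_0}\geq i$. Otherwise it is positive from $J$ to some $t\geq J+i$ and equals $1$ at $t$; then $\nu_t\geq t-J$. Summing the probabilities gives the first claim. The other two follow because the corank changes by at most one at each step.
\end{proof}

For a linear subspace $F\subseteq\mathcal P$, a lattice $\Lambda$ and $j\geq3$ we define
$$P_j(\Lambda,F)=\Prob[\tau\in F,\ \partial\tau\notin F],\qquad\text{where }\tau=\tau_{u(y_{3,j})\Lambda}.$$
Fix $\gamma>0$ and positive integers $d,n$, to be chosen later, and put
$$\Es_j(\Lambda)=\{F:\dim F=d,\ P_j(\Lambda,F)\geq\gamma\}.$$

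Let $b=(b_1,\dots,b_J)$ be a possible value of the first $J$ digits. We think of $\Lambda$ as a lattice to which these digits have already been applied. For $j\leq J$ and a possible value $c=(c_{j-2},c_{j-1},c_j)$ of three digits, we remove the digits up to depth $j$ and apply $c$ instead:
$$\Lambda(j,c)=u\Big(\sum_{j-3<l\leq j}c_lx^{-l}-\sum_{l\leq j}b_lx^{-l}\Big)\Lambda.$$
For $j_0\geq6$ we say that $(\Lambda,b)$ is \emph{stable on $[j_0,J]$} if the sets $\Es_{j-3}(\Lambda(j,c))$, for all $j_0\leq j\leq J$ and all $c$, are one and the same set of $n$ elements.

\begin{lemma}\label{lem:rigid}
Let $G=(g_{il})\in SL_2(\Oo)$ satisfy $G\equiv1\pmod{x^{2j_0}}$. If $(\Lambda,b)$ and $(G\Lambda,b)$ are both stable on $[j_0,J]$, then
$$\val(g_{22}-g_{11})\geq J-1,\qquad\val g_{21}\geq2J-3.$$
\end{lemma}
\begin{proof}
If $\val(g_{21}y)>0$, then $u(y)G$ is the product of a lower triangular element of $SL_2(\Oo)$ and $u(y+\delta(y))$, where
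$$\delta(y)=\frac{g_{12}+(g_{22}-g_{11})y-g_{21}y^2}{g_{11}+g_{21}y}.$$
Therefore
\begin{equation}\label{eq:shear}
r(u(y)G\Lambda)=r\big(u(y+\delta(y))\Lambda\big).
\end{equation}
For two such values $y,\tilde y$, the difference $\delta(y)-\delta(\tilde y)$ is the product of $y-\tilde y$, a unit, and
\begin{equation}\label{eq:factor}
g_{11}(g_{22}-g_{11})-g_{12}g_{21}-g_{11}g_{21}(y+\tilde y)-g_{21}^2y\tilde y.
\end{equation}

Write $\rho=\val(g_{22}-g_{11})$ and $\kappa=\val g_{21}$, and suppose that the conclusion fails. We choose integers $j,\nu$ and a set $Y\subseteq x^{-j}\Oo$ as follows.
\begin{itemize}
\item If $\kappa\geq2\rho+2$, let $j=\nu=\rho+1$ and $Y=x^{-j}\Oo$. Then the first term of \eqref{eq:factor} has the smallest valuation.
\item If $\kappa\leq2\rho+1$, let $j=\lceil\kappa/2\rceil+1$ and $\nu=\lfloor\kappa/2\rfloor$. Let $c_j$ be the digit value different from $b_j$, and let $Y=(c_j-b_j)x^{-j}+x^{1-j}\Oo$. Then the third term of \eqref{eq:factor} has the smallest valuation.
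\end{itemize}
In both cases $j_0\leq j\leq J$ and $j-2\leq\nu\leq j$. Moreover, for $y,\tilde y\in Y$ we have $\val(g_{21}y)>0$ and
\begin{equation}\label{eq:drift}
\val\delta(y)\geq-3,\qquad\val\big(\delta(y)-\delta(\tilde y)\big)=\val(y-\tilde y)+\nu-1.
\end{equation}

Choose triples $c,\tilde c$ which differ only at depth $\nu$; in the second case let both have the chosen value $c_j$. By \eqref{eq:drift}, the class of $\delta(y)$ modulo $\Oo$ does not depend on the coefficients of $y$ at depths up to $j-3$. So on all continuations of $c$ it equals a fixed vector $\delta_c\in x^{-3}\Oo/\Oo=\Bbbk^3$, and similarly for $\tilde c$. Again by \eqref{eq:drift}, $\delta_c-\delta_{\tilde c}=(e,0,0)$ with $e\neq0$.

By \eqref{eq:shear}, on every continuation of $c$ the polynomial $\tau$ obtained from $G\Lambda$ is the translate by $\delta_c$ of the one obtained from $\Lambda$. Translations act linearly on $\mathcal P$ and commute with $\partial$. Hence the common set of $n$ subspaces for $G\Lambda$ is the translate by $\delta_c$ of the common set $\Es$ for $\Lambda$. The same is true of $\delta_{\tilde c}$, so the translation by $(e,0,0)$ permutes $\Es$.

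It follows that every $F\in\Es$ is invariant under $\tau\mapsto\tau+n!\,e\,\partial\tau$. As the characteristic is zero, $\partial F\subseteq F$. This is impossible, because the event $\{\tau\in F,\ \partial\tau\notin F\}$ has probability at least $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:lattice}]
Let $p_j^{(d)}$ be the supremum of $P_j(\Lambda,F)$ over $j$--admissible $\Lambda$ and $\dim F\leq d$. Conditioning on the digits deeper than $i$ and using Lemma \ref{lem:return}, we get $p_j^{(d)}\leq p_i^{(d)}+Cq^{i/10}$ for $j\geq4i$. Hence the limit $p^{(d)}=\lim_jp^{(d)}_j$ exists.

\emph{Step 1: it is enough to show that $p^{(d)}=0$ for all $d$.}
Assume that this is known for every sequence of digits. Let $\Lambda$ be $j$--admissible and $\Lambda'=u(y_{0,j})\Lambda$. Suppose that $r(\Lambda')>0$ and $r(a^{-1}\Lambda')=0$. By Lemma \ref{lem:tau}, $\tau=\tau_{u(y_{3,j})\Lambda}$ vanishes at $(\zeta_1,\zeta_2,\zeta_3)$ and $\partial\tau$ does not. Take for $F$ the space of polynomials vanishing at this point, which is independent of $\tau$. We see that the probability of our supposition tends to zero, uniformly in $\Lambda$.

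Apply this to the digits $(\zeta_{l+2s})_{l\geq1}$ and the lattice $a^{-s}\Lambda$. For fixed $s$ and $R$ we find that
$$\Prob\big[r(a^{-s}\Lambda')>0,\ r(a^{-s-1}\Lambda')=0\big]\to0$$
uniformly over the lattices in the definition of $\varpi_j(R)$. If $r(\Lambda')>0$, then by Lemma \ref{lem:return} one of these events occurs with $s<i$, apart from an event of probability $Cq^i$. Since $i$ is arbitrary, the theorem follows.

From now on we suppose that $p=p^{(d)}>0$, with $d$ minimal. Clearly $d\geq1$.

\emph{Step 2: an extremal sequence.}
Let $n$ be the largest integer for which there exist $j_m\to\infty$, $j_m$--admissible lattices $\Gamma_m$, and sets $\mathcal F_m$ of $n$ subspaces of dimension $d$, such that
$$\max_{F\in\mathcal F_m}|P_{j_m}(\Gamma_m,F)-p|\to0.$$
A largest integer exists. Indeed, the intersection of the events associated with $F\neq F'$ is contained in the event associated with $F\cap F'$. Its probability tends to zero by minimality of $d$, and hence $n\leq1/p$.

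By maximality of $n$ there is $\epsilon\in(0,p)$ such that, for all large $j$, no $j$--admissible lattice has $n+1$ subspaces of dimension $d$ with $P_j\geq p-\epsilon$. We take $\gamma=p-\epsilon$, and put $\Lambda_m'=u(y_{0,j_m})\Gamma_m$ and $J_m=\lfloor j_m/4\rfloor$.

\emph{Step 3: stability.}
We claim that if $j_0$ is a large constant, then for all large $m$ the lattice $\Lambda'_m$, together with its digits, is stable on $[j_0,J_m]$ with probability at least $1/2$.

For $F\in\mathcal F_m$ the variables $Z_j=P_j(u(y_{j,j_m})\Gamma_m,F)$ form a reverse martingale, whose mean tends to $p$. By Lemma \ref{lem:return} and the definition of $p$, we have $Z_{j_0-3}\leq p+\epsilon'$ outside an event of probability $\epsilon'$, where $\epsilon'\to0$ as $j_0\to\infty$. Hence $\E|Z_{j_0-3}-p|\leq4\epsilon'+o(1)$.

Call a lattice at depth $j$ \emph{bad} if it is not $j$--admissible, or if $P_j(\cdot,F)<\gamma$ for some $F\in\mathcal F_m$. If it is not bad and $j$ is large, its set $\Es_j$ equals $\mathcal F_m$. By Doob's inequality and Lemma \ref{lem:return}, the probability that $u(y_{j,j_m})\Gamma_m$ is bad for some $j_0-3\leq j\leq J_m$ is at most
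\begin{equation}\label{eq:bad}
n(4\epsilon'+o(1))/\epsilon+C\sum_{j\geq j_0-3}q^{j/10}.
\end{equation}
Now reveal the digits from the deepest one, and stop at the first $j\in[j_0,J_m]$ for which some $\Lambda'_m(j,c)$ is bad. This condition depends only on the digits deeper than $j$. The next three digits equal $c$ with conditional probability at least $(1-q)^3$. So the probability that we ever stop is at most $(1-q)^{-3}$ times \eqref{eq:bad}. This proves the claim, and we fix $j_0$.

\emph{Step 4: a variety of bounded dimension.}
By Lemma \ref{lem:return} the coranks $r(\Lambda_m')$ are tight. So there is $r_0$ such that the events
$$\Ev_m=\{\Lambda'_m\text{ is stable on }[j_0,J_m]\text{ and }r(\Lambda'_m)=r_0\}$$
satisfy $\limsup\Prob(\Ev_m)>0$. On $\Ev_m$ choose $k\in SL_2(\Oo)$ with $\Lambda_m'=ka^{-r_0}\Lambda_0$. Let $\bar k$ be its class modulo $x^{2j_0}$, which is a point of $\Bbbk^{8j_0}$.

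Let $V\subseteq\Bbbk^{8j_0}$ be a minimal Zariski closed set with
$$\limsup_m\Prob[\Ev_m,\ \bar k\in V]>0.$$
Then $V$ is irreducible, and for each proper closed subset of $V$ the corresponding probability tends to zero.

Let $\ell$ be an arbitrary positive integer. By Lemma \ref{lem:return}, any long enough interval of times contains some $t$ with $r(a^{-t}\Lambda'_m)=0$, with probability as close to one as we wish. So there is $p_0>0$, \emph{independent of $\ell$}, and there is $t\geq2\ell+j_0$, such that
$$\limsup_m\Prob\big[\Ev_m,\ \bar k\in V,\ r(a^{-t}\Lambda'_m)=0\big]\geq p_0.$$
Put $J=2t-\ell-1$. We can fix a value $b$ of the first $J$ digits for which this inequality remains true conditionally on $b$. All the probabilities below are conditional on $b$.

Consider all $k\in SL_2(\Oo)$ such that $\Lambda=ka^{-r_0}\Lambda_0$ has the following two properties: $(\Lambda,b)$ is stable on $[j_0,J]$, and $r(a^{-t}\Lambda)=0$. Write $a^{-t}\Lambda=g\Lambda_0$ with $g\in SL_2(\Oo)$ and $g\equiv1\pmod x$, and let $\bar g$ be the class of $g$ modulo $x^{\ell+1}$.

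\emph{Then $\bar g$ is determined by $\bar k$.} Indeed, let $k$ and $Gk$ be two such matrices with the same class. By Lemma \ref{lem:rigid}, the identity $\det G=1$ and the choice of $t$,
$$a^{-t}Ga^t=\begin{pmatrix}g_{11}&x^{2t}g_{12}\\x^{-2t}g_{21}&g_{22}\end{pmatrix}\equiv1\pmod{x^{\ell+1}}.$$
Replacing $k$ by $Gk$ multiplies $g$ on the left by this matrix.

The two properties, and the value of $\bar g$, are expressed by first order formulas in finitely many coefficients of $k$. Thus the map $\bar k\mapsto\bar g$ has a constructible graph. By minimality of $V$ its domain is dense in $V$. In characteristic zero such a map is regular on some dense open subset $V^\circ$ of $V$. Let $W$ be the closure of the image of $V^\circ$, and let
$$\Ev'_m=\Ev_m\cap\{\bar k\in V^\circ,\ r(a^{-t}\Lambda_m')=0\}.$$
Then $W$ is irreducible, $\dim W\leq8j_0$, and $\bar g\in W$ on $\Ev'_m$. Moreover
\begin{equation}\label{eq:generic}
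\limsup_m\Prob(\Ev'_m)\geq p_0,\qquad\lim_m\Prob[\Ev'_m,\ \bar g\in W']=0
\end{equation}
for every proper closed subset $W'$ of $W$.

\emph{Step 5: the contradiction.}
The group of the matrices $u(w_1x+\dots+w_\ell x^\ell)$ is isomorphic to $\Bbbk^\ell$ and acts freely on the classes $\bar g$ by left multiplication. The stabilizer $B$ of $W$ is an algebraic subgroup, hence a linear subspace because the characteristic is zero. Freeness gives $\dim B\leq\dim W\leq8j_0$.

Changing the $\ell$ digits at depths $J+1,\dots,2t-1$ multiplies $\bar g$ by an element $u(w)$ of this group, and $w$ lies in a finite set which does not depend on $m$. Let $W'$ be the union of the sets $W\cap u(-w)W$ over those $w$ in this finite set which are not in $B$. It is a proper closed subset of $W$.

Fix all the other digits. On the event $\Ev'_m\cap\{\bar g\notin W'\}$ the vector of our $\ell$ digits is confined to a single coset of $B$. In this coset some $\dim B$ coordinates determine the rest, so the event has probability at most $q^{\ell-8j_0}$. By \eqref{eq:generic} we obtain $p_0\leq q^{\ell-8j_0}$, which is false for large $\ell$.
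\end{proof}

\section{The main result}

\begin{theorem}\label{theo:main}
Suppose that $\E\xi=0$ and $\E|\xi|^2=1$. Then $\mu_{X^{(N)}}$ converges weakly in probability to the Brown measure $\mu_\te$.

More generally, let $f\in L^2$ and $\sigma>0$. Then the empirical distribution of eigenvalues of $T^{(N)}(f)+\sigma X^{(N)}$ converges weakly in probability to the law of $f(U)+\sigma Z$, where $U$ is uniform on the unit circle, $Z$ has law $\mu_\te$, and $U,Z$ are independent.

There is a sequence $\sigma_N\to0$ for which the empirical distribution of eigenvalues of $T^{(N)}(f)+\sigma_NX^{(N)}$ converges weakly in probability to the law of $f(U)$.
\end{theorem}

\begin{theorem}\label{theo:invertible}
Let $\xi$ be any nonconstant complex random variable, and let $A^{(N)}$ be non--random Toeplitz matrices. Then
$$\lim_{N\to\infty}\Prob\big[\det(A^{(N)}+\sqrt N\,X^{(N)})=0\big]=0.$$
If in addition $\E|\xi|^2<\infty$ and the entries of $A^{(N)}$ are bounded by $N/2$, then
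$$\lim_{N\to\infty}\Prob\big[s_{\min}(A^{(N)}+\sqrt N\,X^{(N)})\leq\exp(-N^{0.96})\big]=0.$$
\end{theorem}

For $f(w)=w$ the matrix $T^{(N)}(f)$ is the nilpotent shift, and the last part of Theorem \ref{theo:main} recovers the uniform measure on the circle, which is the Brown measure of its limit.

The Zariski closure argument of Section \ref{sec:lattices} gives no rate in Theorem \ref{theo:invertible}, and for this reason we obtain convergence in probability only. It would be interesting to find the true singularity probability for random signs, and to find the density of $\mu_\te$, if it has one.

The proofs use three estimates from Section \ref{sec:technical}: Propositions \ref{prop:tall}, \ref{prop:wegner} and \ref{prop:limit}. We begin with invertibility.

\begin{proof}[Proof of Theorem \ref{theo:invertible}]
We pass to a Hankel matrix with entries $h_{2N-l}=c_{2N-l}+\zeta_l$ for $1\leq l<2N$. Here the numbers $c_l$ are non--random and depend on $N$, and the $\zeta_l$ are independent copies of $\xi$.

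We use a simple Bernoulli decomposition (cf.\ \cite{AGKW}). Choose a half--plane which contains $\xi$ with probability $\theta\in(0,1)$. For each $l$, sample independently $\alpha_l$ from the law of $\xi$ conditioned on this half--plane and $\beta_l$ from the law conditioned on its complement. Let $\zeta_l$ equal $\alpha_l$ with probability $\theta$, and $\beta_l$ otherwise. Conditionally on the pairs $(\alpha_l,\beta_l)$ we are in the setting of Section \ref{sec:lattices}. By Theorem \ref{theo:lattice} and dominated convergence, $\E\varpi_j(R)\to0$ for every $R$.

By \eqref{eq:hankel} the singularity probability is at most $\E\varpi_{2N-1}(0)$. This proves the first part.

For the second part, suppose that the probability in question is at least $p>0$ for infinitely many $N$. We choose constants $m$ and $t$, and put $N'=N-t$. Let us call the sequence $h_1,\dots,h_{2N'-1}$ \emph{good} if its terms are bounded by $N$ and
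$$s_{\min}(H_{N'+m,N'-m})\geq\exp(-N^{0.95}).$$
By Proposition \ref{prop:tall} we can choose $m$ so that, for any fixed $t$ and all large $N$, this fails with probability at most $p/4$. Then we choose $t$ with $\E\varpi_{2t}(m)\leq p/4$.

The sequence $h_1,\dots,h_{2N'-1}$ is independent of the first $2t$ digits and of their pairs. By the reverse Fatou lemma we can fix these pairs, and find good sequences for infinitely many $N$, such that
$$\Prob\big[s_{\min}(H_{N,N})\leq\exp(-N^{0.96})\big]>\varpi_{2t}(m),$$
where now only $\zeta_1,\dots,\zeta_{2t}$ are random. We may assume that the set of values of these digits for which the event occurs does not depend on $N$. To get a contradiction we shall construct a lattice $\Gamma$, with $r(\Gamma)\leq m$, such that
\begin{equation}\label{eq:goal}
r\big(u(y_{0,2t})a^t\Gamma\big)>0
\end{equation}
for all digits in this set.

Fix a nonprincipal ultrafilter on the chosen values of $N$. A sequence of numbers or vectors is \emph{moderate} if, along the ultrafilter, its norm is at most $\exp(CN^{0.95})$ for some $C$. It is \emph{negligible} if its norm is at most $\exp(-CN^{0.95})$ for every $C$. Moderate numbers form a valuation ring in an ultrapower of $\C$, and the negligible ones form its maximal ideal. So the quotient is an algebraically closed field $\Bbbk\supseteq\C$.

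Let $h$ be the generating series of the Hankel sequence, with the first $2t$ digits replaced by zero and with $h_l=0$ for $l\geq2N$. For a fixed integer $s$, let $\Ka_s$ be the $\Bbbk$--vector space of moderate vectors $Q$ for which $H_{N'-s,N'+s}Q$ is negligible, modulo negligible vectors.

For $s\geq m$, the smallest singular value of $H_{N'+s,N'-s}$ is not negligible. The singular value decomposition of this matrix and of its transpose gives
\begin{equation}\label{eq:dims}
\Ka_{-s}=0,\qquad\dim\Ka_s=2s\qquad(s\geq m).
\end{equation}
We identify a vector $Q$ with the polynomial $\sum_{j\geq0}Q_jx^{-j}$. Then $\Ka_s$ and $x^{-1}\Ka_s$ are contained in $\Ka_{s+1}$, so $\Ka=\bigcup_s\Ka_s$ is a $\Bbbk[x^{-1}]$--module. We define a module homomorphism $\iota:\Ka\to K^2$ by
$$\iota(Q)=\Big(\sum_{i\in\Z}(hQ)_{N'+i}\,x^i,\ \sum_{i\in\Z}Q_{N'-i}\,x^i\Big),$$
where each coefficient is taken in $\Bbbk$.

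By construction, $\iota(Q)\in x^{1-s}\Oo^2$ if and only if $Q\in\Ka_s$. By \eqref{eq:dims}, $\iota$ is injective and all nonzero vectors of its image $\Gamma$ have valuation at most $m$. For $i\in\Z$ consider the subspace of $\Bbbk^2$ formed by the coefficients of $x^i$ in the vectors of $\Gamma\cap x^i\Oo^2$. It grows from $0$ to $\Bbbk^2$ as $i$ decreases. Choose two vectors of $\Gamma$ with independent leading coefficients, whose valuations $i_1\geq i_2$ are the places where it grows. Cancelling leading terms shows that they form a basis of $\Gamma$.

Hence $\dim\Ka_s=2s+i_1+i_2$ for large $s$, and so $i_2=-i_1$. Thus $\Gamma=ka^{-i_1}\Lambda_0$ with $k\in GL_2(\Oo)$. Multiplication by the unit $(\det k)^{-1/2}$ does not affect the dimension of any intersection with $x\Oo^2$ considered here, so we may treat $\Gamma$ as a lattice of corank $i_1\leq m$.

Finally, take digits from our set. The true generating series is $h+x^{2N}y_{0,2t}$, and there is a unit vector $Q$ which the true matrix $H_{N,N}$ maps to a negligible vector. The first $N-2t$ rows of this matrix do not contain the digits, so $Q$ is a nonzero element of $\Ka_t$. The same computation as for \eqref{eq:hankel} gives $u(y_{0,2t})a^t\iota(Q)\in x\Oo^2$. This proves \eqref{eq:goal}.
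\end{proof}

We can now treat the determinants. Let $\mu$ denote the law of $f(U)+\sigma Z$.

\begin{lemma}\label{lem:det}
Let $M^{(N)}=T^{(N)}(f)+\sigma X^{(N)}$ be as in Theorem \ref{theo:main}. For every $z\in\C$,
$$\ln\Delta(M^{(N)}-z)\longrightarrow\int\ln|\lambda-z|\,d\mu(\lambda)$$
in probability, and the limit is finite.
\end{lemma}
\begin{proof}
Write $M=M^{(N)}-z$ and $\eta_N=N^{-1/13}$. By Proposition \ref{prop:wegner}, for fixed $\eta\leq1$ and large $N$,
\begin{equation}\label{eq:middle}
\E\big[L_\eta(M)-L_{\eta_N}(M)\big]=\int_{\eta_N}^\eta\E S_v(M)\,\frac{dv}v\leq C\eta^{1/5}.
\end{equation}
Let $s_1\leq\dots\leq s_N$ be the singular values of $M$. We claim that
\begin{equation}\label{eq:small}
L_{\eta_N}(M)-\ln\Delta(M)=\frac1{2N}\sum_i\ln\Big(1+\frac{\eta_N^2}{s_i^2}\Big)\longrightarrow0
\end{equation}
in probability.

The terms with $s_i\geq\eta_N$ contribute at most $S_{\eta_N}(M)$. The number of the remaining terms is at most $2NS_{\eta_N}(M)$. Since $\E S_{\eta_N}(M)\leq CN^{-1/65}$, this number is at most $N^{0.99}$ with probability tending to one. For large $N$ each of the remaining logarithms is at most $2\ln(1/s_i)$.

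The matrix $\sigma^{-1}\sqrt N\,M$ is a Toeplitz matrix of the kind considered in Theorem \ref{theo:invertible}. So with probability tending to one, $\ln(1/s_i)\leq2N^{0.96}$ for all $i$. We use this for $i\leq2\ln N$.

For larger $i$, note that $s_{m+1}$ is at least the smallest singular value of any $N\times(N-m)$ submatrix. Apply Proposition \ref{prop:tall} to all powers of two $m$ with $\ln N\leq m<N$; the failure probabilities add up to $O(1/\ln N)$. With probability tending to one we obtain
$$\ln(1/s_i)\leq C(\ln N)^3(N/i)^{12/13}\qquad(i>2\ln N).$$
The sum of these bounds over $i\leq N^{0.99}$ is $O((\ln N)^3N^{1-1/1300})=o(N)$. This proves \eqref{eq:small}.

By Proposition \ref{prop:limit}, $L_\eta(M)$ converges in probability to the constant $\E L_\eta(f(U)+\sigma\te-z)$. By \eqref{eq:middle} these constants stay bounded as $\eta\to0$. By monotone convergence their limit is
$$\E\ln\Delta(f(U)+\sigma\te-z)=\int\ln|\lambda-z|\,d\mu(\lambda).$$
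Together with \eqref{eq:middle} and \eqref{eq:small} this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
Let $B\subset\C$ be a disc. By Jensen's inequality and Schur's inequality for eigenvalues,
$$\int_B\big|\ln\Delta(M^{(N)}-z)\big|^2\,dz\leq C_B\big(1+\tr(M^{(N)})\gwia M^{(N)}\big),$$
and the right--hand side has bounded expectation. Hence the convergence in Lemma \ref{lem:det} holds in $L^1$ with respect to the product of $\Prob$ and the Lebesgue measure on $B$.

Integrating against the Laplacian of a smooth compactly supported function $\psi$ gives $\int\psi\,d\mu_{M^{(N)}}\to\int\psi\,d\mu$ in probability. As $\mu$ is a probability measure, this proves the first two statements. The third follows by a diagonal argument, because the law of $f(U)+\sigma Z$ converges to the law of $f(U)$ as $\sigma\to0$.
\end{proof}

\section{Technical results}\label{sec:technical}

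\subsection{Rectangular Hankel matrices}

\begin{proposition}\label{prop:tall}
Let $h_l$ be independent copies of a nonconstant random variable $\xi$, shifted by arbitrary non--random numbers. There is a constant $C$, depending only on the law of $\xi$, with the following property. For $C\leq m\leq N$ and $0\leq n\leq N$, the probability that all entries of $H_{n+m+1,n+1}$ are bounded by $N$ and
$$s_{\min}(H_{n+m+1,n+1})\leq\exp\big(-25(\ln N)^3(N/m)^{12/13}\big)$$
is at most $C/m$.
\end{proposition}

A vector which is almost in the kernel is an approximate linear recurrence for the sequence $h$. We sort such recurrences into a few classes, according to the rate at which their coefficients decay at the two ends. Then we show that within each class a short block of entries is determined by the other entries.

\begin{proof}
We number the entries $h_0,\dots,h_{n_1}$, where $n_1=2n+m$, and put $h=\sum h_lx^l$. For positive integers $s$ let
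$$\Phi_s=(\ln N)^3(N/s)^{12/13},\qquad\lambda_s=\Phi_s/s.$$
On the event in question there is a polynomial $Q=\sum_{j=0}^nQ_jx^j$ with $\max|Q_j|=1$ such that
\begin{equation}\label{eq:recurrence}
|(hQ)_l|\leq\exp(-3\Phi_{\lceil m/8\rceil})\qquad(n\leq l\leq n_1).
\end{equation}

\emph{The classes.}
Let $\ell$ be the smallest integer $\ell\geq m/8$ such that, for some $j$, one of $|Q_j|$ and $|Q_{n-j}|$ is at least $\exp(-\Phi_\ell+\lambda_\ell j)$. Every $\ell\geq n/2$ has this property, so $\ell\leq\max(n/2,m/8)+1$. By minimality,
\begin{equation}\label{eq:taper}
|Q_j|,\ |Q_{n-j}|\leq\exp(-\Phi_s+\lambda_sj)\qquad\text{for all $j$ and }m/8\leq s<\ell.
\end{equation}
Reversing both $h$ and $Q$ preserves \eqref{eq:recurrence}. So, at the cost of a factor $2$ in the probability, we may assume that the large coefficient is $Q_j$.

Write $\Phi=\Phi_\ell$ and $\lambda=\lambda_\ell$, and for a polynomial $R$ put $\|R\|=\max_j|R_j|e^{-\lambda j}$. Then $\|Q\|\geq e^{-\Phi}$, whereas $|Q_j|e^{-\lambda j}\leq e^{-3\Phi}$ for $j\geq3\ell$. By Fourier inversion for the part of $Q$ of degree less than $3\ell$, there is a root of unity $\omega$ with $\omega^{3\ell}=1$ such that
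\begin{equation}\label{eq:peak}
|Q(e^{-\lambda}\omega)|\geq\tfrac12\|Q\|.
\end{equation}
We say that $h$ belongs to the class $(\ell,\omega)$ if it has such a polynomial $Q$.

Choose $c>0$ and $q<1$ such that $\xi$ belongs to any disc of radius $c$ with probability at most $q$. Let $b=\lceil3\ln\ell/\ln(1/q)\rceil$ and $\ell'=\lceil1.01\ell\rceil$. For large $m$ we have $b\leq\ell'\leq n_1$.

We claim the following. \emph{If $h,h'$ belong to the class $(\ell,\omega)$ and $h-h'=x^{n_1-\ell'}\delta$ with $\deg\delta<b$, then all coefficients of $\delta$ are at most $c$ in modulus.}

Condition on the entries outside this block. The claim shows that the class has probability at most $q^b\leq\ell^{-3}$. The proposition follows, since $\sum_{\ell\geq m/8}2\cdot3\ell\cdot\ell^{-3}\leq C/m$.

To prove the claim, let $Q,Q'$ correspond to $h,h'$, suppose that some coefficient of $\delta$ exceeds $c$ in modulus, and put $W=QQ'\delta$. We estimate $\|W\|$ in two ways. Below, $o(\Phi)$ refers to the limit $m\to\infty$, uniformly in the other parameters. Note that $\Phi\geq(\ln N)^3$, so both $b\ln N$ and $\lambda b$ are $o(\Phi)$.

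\emph{Lower bound.}
By \eqref{eq:peak}, $\|QQ'\|\geq\|Q\|\|Q'\|/(8n+4)$. Multiplying a polynomial of degree less than $3N$ by $x-w$ multiplies its largest coefficient by at least $\max(1,|w|)/(3N)$; this is seen by long division. The Mahler measure of a polynomial of degree less than $b$ is at least $2^{-b}$ times its largest coefficient. We apply these two facts after the substitution $x\mapsto e^{-\lambda}x$ and get
\begin{equation}\label{eq:lower}
\|W\|\geq c\,e^{-\lambda b}(6N)^{-b}\|QQ'\|\geq e^{-o(\Phi)}\|Q\|\|Q'\|.
\end{equation}

\emph{Upper bound.}
We have $x^{n_1-\ell'}W=Q'\cdot(hQ)-Q\cdot(h'Q')$. Put $M_j=\max(|Q_j|,|Q'_j|)$. In the coefficient of $x^{n_1-\ell'+i}$ on the right--hand side, we separate the terms to which \eqref{eq:recurrence} applies from those whose index is too large or too small. This gives
\begin{equation}\label{eq:three}
|W_i|\leq N^4\Big(e^{-3\Phi}+\max_{j<i-\ell'}M_j+\max_{j<\ell'-m-i}M_{n-j}\Big),
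\end{equation}
where an empty maximum is zero.

Recall that $\|Q\|,\|Q'\|\geq e^{-\Phi}$. After multiplication by $e^{-\lambda i}$, the first two terms in the bracket are at most $e^{-\Phi/100}\|Q\|\|Q'\|$; for the second one we use $\lambda\ell'\geq1.01\Phi$. If $\ell\leq m/2$, the third term is absent.

Suppose that $\ell>m/2$, so that \eqref{eq:taper} is available for $\ell/3\leq s<\ell$. For $i\geq5\ell/6$ we use it with $s=\lceil\ell/3\rceil$. The third term of \eqref{eq:three}, multiplied by $e^{-\lambda i}$, is then at most $\exp(-c_1\Phi+o(\Phi))$, where
$$c_1=3^{12/13}-3^{25/13}\big(1.01-\tfrac56\big)+\tfrac56>2.1.$$
For $i<5\ell/6$ we do not use \eqref{eq:three}. Instead we bound $W=QQ'\delta$ directly by \eqref{eq:taper}, with $s=\lceil4\ell/5\rceil$. This gives $|W_i|e^{-\lambda i}\leq\exp(-c_2\Phi+o(\Phi))$, where
$$c_2=2\big(\tfrac54\big)^{12/13}-\tfrac56\Big(\big(\tfrac54\big)^{25/13}-1\Big)>2.01.$$
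In all cases $\|W\|\leq e^{-\Phi/100+o(\Phi)}\|Q\|\|Q'\|$. For large $m$ this contradicts \eqref{eq:lower}.
\end{proof}

\subsection{Moderately small singular values}

\begin{proposition}\label{prop:wegner}
Let $\E\xi=0$, $\E|\xi|^2=1$ and $\sigma>0$. There is $C$ such that for every non--random Toeplitz matrix $A$ and every $\eta\in[N^{-1/13},1]$,
$$\E S_\eta(A+\sigma X^{(N)})\leq C\eta^{1/5}.$$
\end{proposition}
\begin{proof}
We first assume that $\xi$ is a real standard Gaussian and $\sigma=1$, and show that for all $\eta>0$
\begin{equation}\label{eq:gauss}
\E S_\eta(M)\leq C\eta^{1/5}+1/N,\qquad M=A+X^{(N)}.
\end{equation}
Let $\omega=e^{2\pi i/(2N-1)}$, and for $j$ modulo $2N-1$ let
$$v_j=(2N-1)^{-1/2}(\omega^{jl})_{0\leq l<N}.$$
Then $\sum_jv_jv_j\gwia=1$ and $X^{(N)}=\sum_jd_jv_jv_j\gwia$. Here $d_{-j}=\bar d_j$, the variables $d_0,\dots,d_{N-1}$ are independent, and $d_1,\dots,d_{N-1}$ are rotation invariant Gaussians with variance between $1$ and $2$.

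Complex conjugation followed by the reversal of coordinates is an antiunitary map. It exchanges the Toeplitz matrix $M$ with $M\gwia$ and preserves each $v_j$ up to a phase. Therefore
$$\gamma_j:=\eta\,v_j\gwia(\eta^2+M\gwia M)^{-1}v_j=\eta\,v_j\gwia(\eta^2+MM\gwia)^{-1}v_j.$$
Let $M'=M+v_jv_j\gwia$. We apply the formula for the determinant of a rank two perturbation to $\left(\begin{smallmatrix}M&\eta\\-\eta&M\gwia\end{smallmatrix}\right)$ and obtain
\begin{equation}\label{eq:ratio}
\frac{\det(\eta^2+M'{}\gwia M')}{\det(\eta^2+M\gwia M)}
=\big|1+v_j\gwia M\gwia(\eta^2+MM\gwia)^{-1}v_j\big|^2+\gamma_j^2\geq\gamma_j^2.
\end{equation}

Fix $j\neq0$ and condition on all the variables except $d=d_j$ and $d_{-j}$. By the Cauchy--Binet formula, $\det(\eta^2+M\gwia M)$ is the squared Euclidean norm of a vector $\Psi(d_j,d_{-j})$ which consists of the minors of $M$ multiplied by powers of $\eta$. This vector is affine in each of its two arguments. We normalize it so that the largest of its four vector coefficients has norm one. By \eqref{eq:ratio},
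$$\gamma_j\leq\frac{\|\Psi(d+1,\bar d)\|}{\|\Psi(d,\bar d)\|}\leq\frac{C(1+|d|)^2}{\|\Psi(d,\bar d)\|}.$$

The Carbery--Wright inequality \cite{CW} states that a real polynomial $p$ of degree at most two in Gaussian variables satisfies $\Prob[|p|\leq\epsilon\|p\|_{L^2}]\leq C\epsilon^{1/2}$. Apply it to the real or imaginary part of the component of $\Psi(d,\bar d)$ along the largest coefficient. We get $\E\|\Psi(d,\bar d)\|^{-2/5}\leq C$, and then $\E\gamma_j^{1/5}\leq C$ by the Cauchy--Schwarz inequality. Since $S_\eta(M)=N^{-1}\sum_j\eta\gamma_j$ and $\eta\gamma_j\leq1$, this proves \eqref{eq:gauss}.

For general $\xi$ we use the Lindeberg method \cite{Cha}. Condition on the set $I$ of indices $l$ with $|\xi_l|>N^{1/4}$ and on the corresponding values. We have $\E|I|\leq2\sqrt N$. The remaining variables are independent, their third central moments are $O(N^{1/4})$, and their covariance as vectors in $\mathbb R^2$ tends to that of $\xi$.

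Each variable multiplies a matrix of norm $\sigma N^{-1/2}$. So replacing the remaining variables by Gaussians with the same mean and covariance changes $\E S_\eta$ by $O(N^{-1/4}\eta^{-3})$. Adding centered Gaussians with this covariance at the indices in $I$ changes it by $O(|I|N^{-1}\eta^{-2})$.

For large $N$ the covariance has an eigenvalue at least $1/4$. Thus the resulting matrix is the sum of a real standard Gaussian Toeplitz matrix $X^{(N)}$, multiplied by a scalar of modulus $\sigma/2$, and an independent Toeplitz matrix. We condition on the latter and apply \eqref{eq:gauss}. For $\eta\geq N^{-1/13}$ all the error terms are $O(\eta^{1/5})$.
\end{proof}

\subsection{Regularized determinants}

\begin{proposition}\label{prop:limit}
Under the assumptions of Theorem \ref{theo:main}, for every $\eta>0$ and $z\in\C$,
$$L_\eta\big(T^{(N)}(f)+\sigma X^{(N)}-z\big)\longrightarrow\E L_\eta\big(f(U)+\sigma\te-z\big)$$
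in probability.
\end{proposition}
\begin{proof}
Since $L_\eta$ is Lipschitz and $\tr|T^{(N)}(f)|^2\leq\|f\|_{L^2}^2$, we may assume that $f$ is a trigonometric polynomial.

Let $\psi$ be a smooth function with bounded derivatives. If we replace the variables $\xi_l$ one at a time by Gaussians with the same real covariance, the expectation of $\psi(L_\eta)$ changes in total by at most
$$C\,\E\min\big(|\xi|^2,N^{-1/2}|\xi|^3\big)+O(N^{-1/2}),$$
which tends to zero. So we may also assume that $\xi$ is Gaussian.

Our matrix is the upper left corner of a circulant matrix of size $2N$, built from the variables $\xi_l$ with $-N<l\leq N$. In the Fourier basis the circulant becomes
$$D_N=\diag\big(f(e^{\pi ij/N})+\sigma d_j-z\big),\qquad d_j=N^{-1/2}\sum_l\xi_le^{\pi ijl/N}.$$
Each of the families $(d_j)_{0<j<N}$ and $(d_j)_{N<j<2N}$ consists of independent variables with the law of the entries of $D$. The projection onto the corner becomes a circulant projection $P_N$, whose multiplier is the indicator of half of the roots of unity. The quantity of interest equals $2L_\eta(P_ND_NP_N)-\ln\eta$, computed with the normalized trace in dimension $2N$.

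Truncate the variables $d_j$ at a large constant, and replace the multiplier of $P_N$ by a Fej\'er mean of the indicator of the half circle. This changes $P_ND_NP_N$ by an amount whose expected normalized Hilbert--Schmidt norm is arbitrarily small, uniformly for large $N$. The same is true for the limit operators.

After these changes the matrices are bounded and have bounded bandwidth, so $L_\eta$ is uniformly approximated by traces of $\star$--polynomials. Such a trace is an average over $j$ of bounded functions of the entries of $D_N$ near the position $j$. By the law of large numbers on each of the two families and the continuity of $f$, it converges in probability to the corresponding trace for $P(f(U)+\sigma D-z)P$, with the same changes, averaged over $U$. Removing the approximations completes the proof.
\end{proof}

\end{document}
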